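\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[height=9in,width=6in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\pp}{\mathbb{P}}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cz}{\mathcal{Z}}
\newcommand{\bz}{\bar{\mathcal{Z}}}
\newcommand{\ch}{\mathcal{H}}
\newcommand{\cl}{\mathcal{L}}
\newcommand{\ce}{\mathcal{E}}
\newcommand{\cc}{\mathcal{C}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ww}{\mathbf{W}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\pol}{\mathsf{P}}
\newcommand{\p}{\partial}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Local Brownian property for general initial data]{Local Brownian property of the KPZ equation for general initial data, uniformly in time}
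\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\ch(t,x)$ be the Hopf-Cole solution of the KPZ equation on the line, started from any initial data for which it survives beyond time $t$. We prove that its spatial increments on a bounded interval have a density with respect to Wiener measure which belongs to $L^p$ for every $p<\infty$. Under the KPZ scaling the bounds are uniform as $t\to\infty$. In particular, $\ch(t,\cdot)$ is locally a Brownian motion plus a function with square integrable derivative. In the limit we obtain the same $L^p$ bounds for the KPZ fixed point with general initial data, as conjectured by Hammond and by Calvert, Hammond and Hegde.
\end{abstract}

\maketitle

\section{Introduction and statement of the results}

The \emph{KPZ equation} \cite{KPZ}
\[\p_t\ch=\tfrac12(\p_x\ch)^2+\tfrac12\p_x^2\ch+\xi\]
describes an interface growing under a space-time white noise $\xi$. We work with its Hopf-Cole solution $\ch=\log\cz$, where $\cz$ solves the stochastic heat equation
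\begin{equation}\label{eq:she}
\p_t\cz=\tfrac12\p_x^2\cz+\cz\xi,\qquad \cz(0,\cdot)=\mu,
\end{equation}
and $\mu$ is a positive measure on $\rr$. The choice $\mu=\delta_0$ is the \emph{narrow wedge}. Modulo height shifts, the law $\ww$ of standard two-sided Brownian motion is invariant \cite{BG}. The question studied here is how closely an arbitrary solution resembles this equilibrium on a bounded interval.

Quastel and Remenik \cite{QR} showed that, at a fixed time, the narrow wedge solution is a Brownian motion (the equilibrium solution with the same noise) plus a function of locally finite variation. On the circle, Hairer \cite{Hai} proved that differences of solutions have regularity $\frac32-$, and absolute continuity with respect to equilibrium follows from the strong Feller property \cite{HM}. None of these results is uniform in time. For the narrow wedge, uniform comparisons with Brownian bridge on the scale $t^{2/3}$ come from the Gibbs property of the KPZ line ensemble: Corwin and Hammond \cite{CH} proved tightness of the density, and Wu \cite{Wu1} made the comparison quantitative. That Gibbs property is not available for general initial data.

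More is known about the $t\to\infty$ limit, the \emph{KPZ fixed point} \cite{MQR}. For the narrow wedge, its density with respect to Brownian motion is in every $L^p$ \cite{CHH}, and is in fact bounded \cite{Dau}. For general data, Hammond \cite{Ham} and Calvert, Hammond and Hegde \cite{CHH} cut the profile into a random number of patches, each taken from a process with density in $L^{3-}$. They conjectured that one patch suffices and that the density is in $L^p$ for all $p<\infty$. Sarkar and Vir\'ag \cite{SV} proved absolute continuity. Tassopoulos and Sarkar gave a quantitative version without $L^p$ bounds \cite{TS1} and proved mutual absolute continuity \cite{TS2}; the latter paper records the conjecture as open.

We prove the $L^p$ bounds for the KPZ equation itself, uniformly in time. For $a\ge2$, call $\mu$ \emph{$(a,t)$-admissible} if
\begin{equation}\label{eq:adm}
0<\int e^{-(1-1/a)x^2/2t}\mu(dx)\le e^{at^{1/3}}\mu\big([-at^{2/3},at^{2/3}]\big)<\infty .
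\end{equation}
For fixed $t$, a nonzero $\mu$ satisfies this for some $a$ exactly when its heat flow remains finite beyond time $t$. Narrow wedge and flat data satisfy it for all $t\ge1$ with a single $a$. Set
\[\fh_t(x)=t^{-1/3}\big(\ch(t,t^{2/3}x)-\ch(t,0)\big),\qquad |x|\le a.\]

\begin{thm}\label{thm:main}
There is an absolute constant $\theta<1$, and for each $a\ge2$ a constant $C_a$, with the following property. If $t\ge1/a$, $\mu$ is $(a,t)$-admissible, and $A\subseteq C([-a,a])$ is a Borel set with $\ww(A)\le e^{-L}$, $L\ge0$, then
\begin{equation}\label{eq:main}
\pp(\fh_t\in A)\le C_a\,e^{-L+L^\theta}.
\end{equation}
Consequently $\fh_t$ has a density with respect to Wiener measure, and for every $p<\infty$ its $L^p$ norm is bounded by a constant depending only on $a$ and $p$.
\end{thm}

This yields a decomposition of the type found in \cite{QR}, now for all initial data, uniformly in time, and with a remainder in the Cameron-Martin space.

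\begin{thm}\label{thm:drift}
For $a,t,\mu$ as in Theorem \ref{thm:main}, there are a standard Brownian motion $\mathcal B$ started at $-a$ and a process $v$, both adapted to the increments of $\fh_t$, such that
\[\fh_t(x)-\fh_t(-a)=\mathcal B(x)+\int_{-a}^xv(y)\,dy,\qquad \ee\exp\Big(\frac1{12}\int_{-a}^av^2\Big)\le C_a.\]
\end{thm}

Here $\mathcal B$ is not the equilibrium solution. One should not expect a uniform bound for that choice, since differences of solutions become singular in the limit \cite{BGH}. The finite variation statement of \cite{QR} does extend to all our initial data, for a simple reason noted after \eqref{eq:tp}.

Our last result settles the conjecture. Let $\mathcal S$ be the Airy sheet \cite{DOV}. The KPZ fixed point at time $1$ started from $h_0:\rr\to[-\infty,\infty)$ is $\fh(y)=\sup_x\{h_0(x)+\mathcal S(x,y)\}$; other times are obtained by scaling.

\begin{thm}\label{thm:fp}
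Let $a\geq 2$. Suppose that $h_0(x)\le a+(1-1/a)x^2$ for all $x$, and that $h_0(x_0)\ge-a$ for some $|x_0|\le a$. Then the conclusions of Theorems \ref{thm:main} and \ref{thm:drift} hold for $(\fh-\fh(0))/\sqrt2$ on $[-a,a]$.
\end{thm}

Our $\theta$ is close to $1$. We do not determine its best value, nor for which initial data the density is bounded.

The proof uses units in which the total time is $L$. Its main step shows that in one unit of time a reasonable profile becomes, with probability close to one, uniformly close to a random function whose law is dominated by a measure with Lipschitz log-density. The mechanism is that the dynamics reads each small piece of the profile only with small probability, which contracts relative entropy. Time reversal shows that Lipschitz log-densities are preserved from then on. There are of order $L$ opportunities for the main step to succeed, so all of them fail with probability $O(e^{-L})$. A final change of the noise converts uniform closeness into a comparison of laws.

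Several ingredients have known antecedents. Comparison with drifted equilibria appears in \cite{QR,CP,Pim}, and Lemma \ref{lem:lip} is an analogue for densities of \cite[Theorem 2]{QR}. The entropy contraction uses Shearer's inequality \cite{CGFS}, in the spirit of the revealment method \cite{SS}. Coupling by change of measure is a standard route to Harnack inequalities \cite{ATW}.

\section{Proofs}

The letters $C,c$ denote positive constants which may change from line to line, and $p_r$ is the centred Gaussian density of variance $r$. \emph{Auxiliary variables} are additional random variables, independent of the noise and of each other.

\subsection{The Green's function}

We use three known facts.

\smallskip\noindent(F1) \cite{AKQ,AJRS} Equation \eqref{eq:she} has a continuous, strictly positive Green's function $\cz(s,x;t,y)$, determined by the noise on $[s,t]$ and satisfying the Chapman-Kolmogorov equation, and $\cz(t,y)=\int\cz(0,x;t,y)\mu(dx)$. Put $\bz_T(x,y)=\cz(0,x;T,y)/p_T(x-y)$. The law of this field is invariant under translating $x$, translating $y$, and exchanging $x$ and $y$. For $x\le x'$ and $y\le y'$,
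\begin{equation}\label{eq:tp}
\cz(s,x;t,y)\,\cz(s,x';t,y')\ge\cz(s,x;t,y')\,\cz(s,x';t,y).
\end{equation}
(Splitting $\mu$ at the origin, \eqref{eq:tp} shows that $\cz(t,\cdot)/\cz(0,0;t,\cdot)$ is a sum of two monotone functions. Hence any two solutions of the KPZ equation with the same noise differ by a function of locally finite variation.)

\smallskip\noindent(F2) There are $T_0\in(0,1]$ and $c,z_0>0$ such that, for $z\ge z_0$,
\begin{align*}
\pp\Big(\sup_{0\le y\le T^{2/3}}\big|\log\bz_T(0,y)+\tfrac T{24}\big|>zT^{1/3}\Big)&\le e^{-cz^{3/2}}&&(T\ge T_0),\\
\pp\big(\log\bz_T(0,0)\le-zT^{1/4}\big)&\le e^{-cz^2}&&(T\le T_0).
\end{align*}
The first bound combines \cite[Theorem 1.3]{CGH} with the one-point tails of \cite{CG1,CG2}. The second is \cite[Theorem 1.7]{DG}.

\smallskip\noindent(F3) Brownian motion with any drift is invariant modulo constants. Moreover, if $\ch(0,\cdot)$ has law $\ww$ then, with each function taken modulo constants,
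\begin{equation}\label{eq:rev}
\big(\ch(0,\cdot),\ch(t,\cdot)\big)\overset{d}{=}\big(-\ch(t,\cdot),-\ch(0,\cdot)\big).
\end{equation}
Indeed, stationary asymmetric simple exclusion at density $\frac12$ is invariant under time reversal composed with the exchange of particles and holes. This exchange changes the sign of the height increments, and the identity passes to the weakly asymmetric limit by \cite[Theorem 2.3]{BG}.

\smallskip
Fix a scaling parameter $\gamma>0$. For $s<s'$, always writing $r=s'-s$, define
\begin{gather*}
e^{\gamma\cl_{s,s'}(x,y)}=\gamma^2e^{\gamma^3r/24}\cz(\gamma^3s,\gamma^2x;\gamma^3s',\gamma^2y)=p_{r/\gamma}(x-y)\,e^{\gamma F_{s,s'}(x,y)},\\
\Phi_{s,s'}f(y)=\gamma^{-1}\log\int e^{\gamma(f(x)+\cl_{s,s'}(x,y))}dx .
\end{gather*}
Let $\pol^f_y(dx)$ be the probability measure proportional to the last integrand. By \eqref{eq:tp} it is stochastically increasing in $y$. We omit $s,s'$ when they are clear, and write $\sigma\Phi$ for the law of $\Phi f$ when $f$ has law $\sigma$ and is independent of the noise. By Brownian scaling, (F3) holds for $\Phi$. In particular $\fm\Phi=\fm$, where $\fm$ is the $\sigma$-finite law of a two-sided Brownian motion whose value at $0$ is distributed according to Lebesgue measure.

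\begin{lem}\label{lem:shape}
For $T\le T_0$ and $q\ge1$,
\begin{equation}\label{eq:mom}
\|\bz_T(x,y)\|_q+\|1/\bz_T(x,y)\|_q\le Ce^{Cq^2T}.
\end{equation}
For all $\gamma>0$, $s<s'$ and $\ell\ge1$, the event $\ce_\ell(s,s')$ that
\[|F_{s,s'}(x,y)|\le C\gamma^{-1}+Cr^{1/3}\big[\ell+\log\big(1+r^{-2/3}(|x|+|y|)\big)\big]^{2/3}\quad\text{for all }x,y\]
has probability at least $1-e^{-\ell}$. The constants are absolute.
\end{lem}

\begin{proof}
Let $T\le T_0$. The negative moments in \eqref{eq:mom} follow from (F2). By hypercontractivity, for $q\geq 2$ the $L^q$ norm of $\bz_T(0,y)$, or of an increment of it, is at most the $L^2$ norm of the same quantity with the noise multiplied by $\sqrt{q-1}$. For that noise the two-point function is
\[1+(q-1)\int_0^\infty e^{(q-1)z-z(z+|y-y'|)/T}dz,\]
by the law of the local time of a Brownian bridge. This gives \eqref{eq:mom}, and also
\[\|\bz_T(0,y)-\bz_T(0,y')\|_q\le Ce^{Cq^2T}(|y-y'|/\sqrt T)^{1/2}.\]
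H\"older's inequality gives the same increment bound for $1/\bz_T$. By Kolmogorov's chaining argument, $\|\sup_{0\le y\le\sqrt T}\bz_T(0,y)^{\pm1}\|_q\le Ce^{Cq^2T}$ for $q\ge4$.

Now put $T=\gamma^3r$ and $d=r^{2/3}$. Use Markov's inequality with $q=4(\ell/T)^{1/3}$ if $T\le T_0$, and (F2) otherwise. In both cases $\sup_{[0,d]}|F(0,\cdot)|\le C(\gamma^{-1}+r^{1/3}\ell^{2/3})$ with probability at least $1-2e^{-\ell}$. By (F1) the same holds on each side of the square $[0,d]^2$. The bound extends to the whole square, since \eqref{eq:tp} gives
\[\cl(0,y)-\cl(0,0)\le\cl(x,y)-\cl(x,0)\le\cl(d,y)-\cl(d,0).\]
Finish with a union bound over the squares $d(i,j)+[0,d]^2$, replacing $\ell$ by $\ell+C\log(2+|i|+|j|)$.
\end{proof}

\begin{lem}\label{lem:loc}
Let $0<\kappa<1$, $E\ge1/\gamma$ and $y,z\in\rr$. Suppose that for all $x$
\[-E-\frac{(x-y)^2}{\kappa r}\le f(x)+F(x,y)-z\le E+(1-\kappa)\frac{(x-y)^2}{2r}.\]
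Then $|\Phi f(y)-z|\le C_\kappa E$ and $\pol_y^f\big(|x-y|>C_\kappa\sqrt{rE}\big)\le e^{-\gamma E}$.
\end{lem}

\begin{proof}
The integral of $p_{r/\gamma}(x-y)e^{\gamma(f(x)+F(x,y)-z)}$ over $\rr$ is at least $(1+2/\kappa)^{-1/2}e^{-\gamma E}$. Its integral over $|x-y|\ge R$ is at most $\kappa^{-1/2}e^{\gamma E-\gamma\kappa R^2/2r}$.
\end{proof}

Say that a function $\phi$ is \emph{$\lambda$-sandwiched} by $B^\pm$ on $[k,k+2]$ if, for $k\le y\le y'\le k+2$,
\[B^-(y')-B^-(y)-\lambda(y'-y)-Ce^{-\gamma}\le\phi(y')-\phi(y)\le B^+(y')-B^+(y)+\lambda(y'-y)+Ce^{-\gamma}.\]

\begin{lem}\label{lem:sand}
Let $\gamma\ge1$, $r\le1$, $X\ge2$, $k\in\rr$, and $\lambda=CX/r$. There are standard Brownian motions $B^\pm$, determined by the noise on $[s,s']$ and auxiliary variables, such that with probability at least $1-Ce^{-X}$ all the functions $\cl(x,\cdot)$, $|x-k|\le X$, are $\lambda$-sandwiched by $B^\pm$ on $[k,k+2]$. The same holds with the two variables of $\cl$ exchanged.
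\end{lem}

\begin{proof}
Take $k=0$. Let $f(x)=B(x)+\lambda x$ with $B$ an auxiliary Brownian motion. By (F3), $B^+(y)=\Phi f(y)-\Phi f(0)-\lambda y$ is a Brownian motion. The density of $\pol_0^f$ is proportional to $p_{r/\gamma}(x-\lambda r)e^{\gamma(B(x)+F(x,0))}$. By Lemma \ref{lem:shape} and translation invariance, with probability $1-Ce^{-X}$,
\[|B(x)-B(\lambda r)+F(x,0)|\le C'X+(x-\lambda r)^2/4r\quad\text{for all }x,\]
where $C'\ge1$ does not depend on $\lambda$. Apply Lemma \ref{lem:loc} with the Gaussian centred at $\lambda r$. If $\lambda r/X$ is a large enough constant, we get $\pol_y^f([X,\infty))\ge1-e^{-2\gamma}$ for $y=0$, and hence for all $y\ge0$. For $x\le X$ and $0\le y\le y'$, \eqref{eq:tp} gives
\[\Phi f(y')-\Phi f(y)\ge\cl(x,y')-\cl(x,y)+\gamma^{-1}\log\pol_y^f([X,\infty)),\]
which is the upper bound. The lower bound is symmetric, using drift $-\lambda$ and the endpoint $y=2$. The last assertion follows from (F1).
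\end{proof}

\subsection{Lipschitz densities}

Consider continuous functions of at most linear growth, modulo constants. By Lemma \ref{lem:shape}, $\Phi$ almost surely preserves this space. Let $\cc_b$ be the set of measures $\rho\ww$ on it, of mass at most $1$, for which
\[\rho(g+\psi)\le e^{b\TV(\psi)}\rho(g)\]
for all $g$ and all continuous $\psi$ of finite total variation $\TV(\psi)$ on $\rr$. This set is closed under mixtures. It is also closed under replacing the increments outside an interval $I$ by independent Brownian ones, which replaces $\rho$ by its average $\rho_I$ over those increments.

\begin{lem}\label{lem:lip}
If $\sigma\in\cc_b$ then $\sigma\Phi\in\cc_b$. If moreover $A$ depends only on the increments in $I$ and $\ww(A)\le e^{-L}$, then $\sigma(A)\le\exp(-L+b\sqrt{2|I|L})$.
\end{lem}

\begin{proof}
If $\psi$ is bounded and monotone, then
\[\Phi(g+\psi)(y)-\Phi g(y)=\gamma^{-1}\log\int e^{\gamma\psi}\,d\pol_y^g\]
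is monotone in $y$ and lies between $\inf\psi$ and $\sup\psi$. By the Jordan decomposition, $\TV(\Phi(g+\psi)-\Phi g)\le\TV(\psi)$ for every $\psi$. By \eqref{eq:rev}, $\sigma\Phi$ has density $g\mapsto\ee\rho(-\Phi(-g))$. The first claim follows.

Unless $\sigma=0$, the function $\log\rho_I$ is almost surely finite by the zero-one law. It is $b\sqrt{|I|}$-Lipschitz along the Cameron-Martin space, and its mean is at most $0$ by Jensen's inequality. Gaussian concentration \cite{Bog} gives $\|\rho_I\|_p\le e^{pb^2|I|/2}$, so $\sigma(A)\le\exp(-L+L/p+pb^2|I|/2)$ for $p\ge1$. Take $p^2=2L/(b^2|I|)$. If this is less than $1$, the claim is trivial.
\end{proof}

We will use the following reference measures. Given integers $V\ge1$ and $N\ge2$, put $x_i=i/N$ for $|i|\le NV$, and call the intervals $[x_i,x_{i+1}]$ \emph{cells}. Let $\bc=(c_i)$ satisfy $|c_{i+1}-c_i|\le1$. Let $\Omega_\bc$ be the set of continuous $g$ with $g(x_i)\in[c_i,c_i+N^{-2})$ for all $i$. Under $\pi_\bc$, the values $g(x_i)$ are independent and uniform on these intervals, they are joined by independent Brownian bridges, and $g$ is continued outside $[-V,V]$ by independent Brownian motions.

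\begin{lem}\label{lem:ref}
{\upshape(a)} $\pi_\bc\le e^{CVN^2}\fm$, and $\fm(\,\cdot\cap\Omega_\bc)\le e^{CV}\fm(\Omega_\bc)\,\pi_\bc$.

{\upshape(b)} Modulo constants, $\pi_\bc\le N^{C(1+V/N)}\sigma_\bc$ for some $\sigma_\bc\in\cc_{2N^6}$.
\end{lem}

\begin{proof}
Only the laws of $z_i=g(x_i)$ need to be compared. Under $\fm$ their density is $\prod_ip_{1/N}(z_{i+1}-z_i)$. On $\Omega_\bc$ all increments are at most $2$ in absolute value. So each of the $2NV$ factors is at least $e^{-CN}$, and its logarithm varies by at most $C/N$. This proves (a).

For (b), split the indices into blocks $J$ of $N^2$ consecutive ones, the last possibly shorter. There are $n\le C(1+V/N)$ blocks. Let $\phi(u)$ be the probability density proportional to $\exp(-N^4\dist(u,[0,N^{-2}]))$. The uniform density on $[0,N^{-2})$ is at most $(1+2N^{-2})\phi$. The function
\[\phi_J(z)=\int\prod_{i\in J}\phi(z_i-c_i-u)\,du\]
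is a probability density for the increments within $J$. Since $\log\phi$ is $N^4$-Lipschitz, $\log\phi_J$ is $N^6$-Lipschitz in total variation, and $\prod_{i\in J}\phi(z_i-c_i)\le N^6\phi_J(z)$.

Let $\varrho$ be the product of the $\phi_J$ and of a factor $\frac12e^{-|z_{i+1}-z_i|}$ for each increment joining two blocks. The density of the increments under $\pi_\bc$ is at most $(CN^6)^n\varrho$, and vanishes unless they are all at most $2$ in absolute value. Hence we can take $\sigma_\bc=\rho\ww$ with
\[\rho=\varrho\Big/\prod_ip_{1/N}\big(|z_{i+1}-z_i|\wedge2\big).\]
Its mass is at most $1$, and $\log\rho$ has Lipschitz constant at most $N^6+2N$.
\end{proof}

\subsection{From uniform closeness to a comparison of laws}

The next lemma concerns the unscaled equation.

\begin{lem}\label{lem:gir}
Let $\beta\ge1$ and $0<\tau\le\min\{T_0,1/(1000\beta)\}$. There is $C=C(\beta,\tau)$ such that the following holds for $\ell\ge1$, $R\ge C\ell^{1/3}$ and $\Delta>0$. Let $\cz,\cz'$ solve \eqref{eq:she} from $e^\phi,e^{\phi'}$, where $\phi,\phi'$ are continuous and
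\[|\phi(x)|,|\phi'(x)|\le\beta(R^2+x^2)\ \text{ on }\rr,\qquad|\phi-\phi'|\le\Delta\ \text{ on }[-R,R].\]
Then for every Borel set $A$ of functions on $J=[-R/4,R/4]$,
\[\pp(\cz(\tau,\cdot)\in A)\le\exp\Big(C\Delta^2R+C\sqrt{(1+\Delta^2R)\ell}\Big)\,\pp(\cz'(\tau,\cdot)\in A)+Ce^{-\ell}.\]
\end{lem}

\begin{proof}
Drive all equations by the same noise. Suppose that $0<Y\le\cz+\cz'$ is an adapted mild solution of $\p_sY=\frac12\p_x^2Y+Y(\xi+v)$ on $(0,\tau)$, with $v$ adapted. Let $Y^0$ solve \eqref{eq:she} with the same initial data. Then for $Q>0$,
\begin{equation}\label{eq:gir}
\pp(Y(\tau,\cdot)\in A)\le e^{Q/2+2\sqrt{Q\ell}}\,\pp(Y^0(\tau,\cdot)\in A)+e^{-2\ell}+\pp\Big(\iint v^2\ge Q\Big),
\end{equation}
where $Y(\tau,\cdot)$ on $J$ is understood as a pointwise limit in probability. To see this, stop $v$ when $\iint v^2$ reaches $Q$. By Girsanov's theorem the shifted noise is white under a measure $\mathbb Q$ with $\log(d\pp/d\mathbb Q)=\iint v\xi+\frac12\iint v^2$. This exceeds $Q/2+2\sqrt{Q\ell}$ with $\pp$-probability at most $e^{-2\ell}$. Up to the stopping time, $Y$ is the solution driven by the shifted noise: the usual $L^2$ uniqueness argument applies under $\mathbb Q$, because $d\mathbb Q/d\pp$ has all moments.

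Write $\cz=U+O$ and $\cz'=U'+O'$, where $U,U'$ start from the data restricted to $[-R,R]$ and $O,O'$ from the rest. A subscript $0$ denotes initial data. For $s\le\tau$, Gaussian integration gives, with or without primes,
\begin{equation}\label{eq:heat}
\begin{aligned}
p_s*O_0^2(y)&\le Ce^{-100\beta R^2},& p_s*U_0(y)&\ge ce^{-2\beta R^2}&&(|y|\le R/2),\\
p_s*U_0(y)&\le Ce^{-100\beta y^2},& p_s*O_0(y)&\ge ce^{-2\beta y^2}&&(|y|\ge2R).
\end{aligned}
\end{equation}
By \eqref{eq:mom} and the inequalities of Minkowski and Jensen, each of these four solutions $Z$ satisfies, for all $q\geq1$,
\begin{equation}\label{eq:mom2}
\|Z(s,y)\|_q\le Ce^{Cq^2}p_s*Z_0(y),\qquad\|1/Z(s,y)\|_q\le Ce^{Cq^2}/p_s*Z_0(y).
\end{equation}
From now on $q=4\ell^{1/3}$.

\emph{Changing the outer data.} Put $d(y)=\dist(y,J)$, $\varrho=\tau-s+d(y)^2$, $m=4q$, and $k=2m^2\varrho^{-1}\mathbf 1_{d\le1}$. Let $O_k\le O$ and $O_k'\le O'$ be the solutions with the additional potential $-k$. On $\{d\le1\}$ we have $(\p_s-\frac12\p_y^2+k)\varrho^m\ge0$, and $\varrho\ge\tau$ when $s=0$ or $d=1$. So a Brownian path run backwards from $(s,y)$ and killed at rate $k$ survives with probability at most $(\varrho/\tau)^m$. By Feynman-Kac, Cauchy-Schwarz and \eqref{eq:heat}, $\ee O_k\le Ce^{-50\beta R^2}(\varrho/\tau)^{m/2}$ on $\{d\le1\}$. Since $\ee O_k^q\le(\ee O_k)^{1/2}(\ee O^{2q-1})^{1/2}$, we get
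\[\|O_k\|_q\le Ce^{Cq^2-50\beta R^2}\varrho\qquad\text{on }\{d\le1\},\]
and likewise for $O_k'$.

Thus $Y=U+O_k'+(O-O_k)$ starts from $U_0+O_0'$ and ends at $\cz(\tau,\cdot)$ on $J$. It has $v=k(O_k-O_k')/Y$, and $Y\ge U$. By \eqref{eq:heat} and \eqref{eq:mom2},
\[\Big\|\iint v^2\Big\|_{q/4}\le CRq^4e^{Cq^2-96\beta R^2}\le e^{-2\ell^{2/3}}.\]
Therefore $\pp(\iint v^2\ge1)\le e^{-2\ell}$, and \eqref{eq:gir} with $Q=1$ compares $\cz$ with $U+O'$.

\emph{Changing the inner data.} Let $\chi(0)=0$ and $\chi'=\eta\big(\min\{\chi,1-\chi\}+(e^\Delta-1)^{-1}\big)$, with $\eta$ chosen so that $\chi(\tau)=1$. Integrating gives $\eta\le2\Delta/\tau$. The process $Y=\chi U+(1-\chi)U'+O'$ starts from $\cz'_0$ and ends at $U+O'$, and $v=\chi'(U-U')/Y$. Since $|U-U'|\le(e^\Delta-1)\min\{U,U'\}$, we have $\chi'|U-U'|\le\eta(\chi U+(1-\chi)U')$. Hence
\[|v|\le\eta\min\{1,(U+U')/O'\}.\]
Use the first bound for $|y|\le2R$. For $|y|>2R$ use the second, together with \eqref{eq:heat} and \eqref{eq:mom2} as above. This gives $\pp(\iint v^2\ge\eta^2(4R+1))\le e^{-2\ell}$, so \eqref{eq:gir} compares $U+O'$ with $\cz'$. Combining the two comparisons proves the lemma.
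\end{proof}

\subsection{One unit of time}

From here on $L$ is large, $\Lambda=\log L$ and $V=\lceil L\Lambda\rceil$. Call a continuous function $f$ \emph{regular} if it is constant on each side of $[-V,V]$ and
\begin{equation}\label{eq:reg}
|f(x)-f(y)|\le\Lambda^4\big(|x-y|+1+\gamma^{-1}\big)\quad\text{for all }x,y.
\end{equation}
Set $\delta_*=\Lambda^9(1+\gamma^{-1})$ if $\gamma<L^{1/15}$, and $\delta_*=\gamma^{-10}$ otherwise. The central estimate of the paper is the following.

\begin{prop}\label{prop:step}
There is an absolute constant $\theta_1<1$ with the following property. For large $L$, every $\gamma\ge L^{-1/2}$ and every regular $f$, there are an event $G$ and a random continuous function $g$, determined by the noise on $[0,1]$ and auxiliary variables, such that:
\begin{enumerate}
\item[(i)] $\pp(G)\ge1-e^{-10}$;
\item[(ii)] on $G$ we have $|g-\Phi_{0,1}f|\le\delta_*$ on $[-V,V]$, and $|g(x)-f(x)|\le L+|x|$ on $\rr$;
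\item[(iii)] modulo constants, $\pp(G,\,g\in\cdot\,)\le\exp(L^{\theta_1})\,\sigma$ for some $\sigma\in\cc_{L^{1/8}}$.
\end{enumerate}
\end{prop}

The work lies in the case $\gamma\ge L^{1/15}$, which we assume in the next two lemmas. Normalize $f(0)=0$, and put
\[s_n=2^{-n},\qquad V_n=2^nV,\qquad X_n=(\log V_n)^5,\qquad f_n=\Phi_{0,s_n}f.\]
Fix $\alpha>0$; in these two lemmas, how large $L$ must be depends on $\alpha$. We consider integers $n\ge1$ and $N$ with
\begin{equation}\label{eq:N}
L^\alpha\le N\le\gamma^{30},\qquad2^n\le N^{1/20}.
\end{equation}
Note that then $V_n\le N^{1+2/\alpha}$. Cells and the measures $\pi_\bc$ now refer to the mesh $1/N$ on $[-V_n,V_n]$, and $k$ runs over the integers in this interval.

\begin{lem}\label{lem:R}
Assume \eqref{eq:N}. Outside an event of probability $C/V_n$:
\begin{enumerate}
\item[(R1)] $|f_n(y)-f(y)|\le C\log^8(V_n+|y|)$ for all $y$.
\item[(R2)] On each $[k,k+2]$, the function $f_n$ is $N^{1/10}$-sandwiched by Brownian motions $B_k^\pm$, and it oscillates by at most $CN^{-2/5}$ on each cell.
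\item[(R3)] $\ce_{\log V_n}(s_n,s_{n-1})$ holds. On each $[k,k+2]$, the functions $\cl_{s_n,s_{n-1}}(\cdot,y)$ with $|y-k|\le X_n$ are $N^{1/10}$-sandwiched by Brownian motions $\tilde B_k^\pm$, and they oscillate by at most $CN^{-2/5}$ on each cell there.
\end{enumerate}
Apart from auxiliary variables, the $B_k^\pm$ use only the noise on $[0,s_n]$, and the $\tilde B_k^\pm$ only the noise on $[s_n,s_{n-1}]$.
\end{lem}

\begin{proof}
On $\ce_{\log V_n}(0,s_n)$, Lemma \ref{lem:loc} applies with $\kappa=\frac12$, $z=f(y)$ and $E=C\log^8(V_n+|y|)$. This gives (R1). It also shows that, for $y\in[k,k+2]$, restricting the integral defining $f_n(y)$ to $|x-k|\le X_n$ changes $f_n(y)$ by at most $e^{-\gamma}$. The sandwiches now follow from Lemma \ref{lem:sand} with $X=X_n$, since $C2^nX_n\le N^{1/10}$. Finally, the probability that one of the Brownian motions oscillates by more than $N^{-2/5}$ on a cell of its interval is at most $CNV_ne^{-cN^{1/5}}\le1/V_n$.
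\end{proof}

An \emph{$(n,K,\delta,\ep)$-approximation} is a pair $(G,g)$, determined by the noise on $[0,s_n]$ and auxiliary variables, such that
\[\pp(G)\ge1-\ep,\qquad\sup_{[-V_n,V_n]}|g-f_n|\le\delta\ \text{ on }G,\qquad\pp(G,\,g\in\cdot\,)\le e^K\fm.\]

\begin{lem}\label{lem:contr}
There is $\kappa=\kappa(\alpha)\in(0,\frac14]$ such that the following holds. Assume \eqref{eq:N} and $N\le\gamma$. Suppose there is an $(n,K,\delta,\ep)$-approximation with $K\ge\max\{V_n,N\}$, $\delta\le1/N$ and $\ep\le\frac14$. Then there is an
\[\big(n-1,\ N^{-\kappa}K+CV_nN^2,\ \delta+e^{-\sqrt\gamma},\ \ep+N^{-\kappa}+C/V_n\big)\text{-approximation}\]
$(G',g')$. Moreover, for some probability weights $\nu(\bc)$,
\begin{equation}\label{eq:mix}
\pp(G',\,g'\in\cdot\,)\le\exp(N^{-\kappa}K)\sum_\bc\nu(\bc)\,\pi_\bc\Phi_{s_n,s_{n-1}}.
\end{equation}
\end{lem}

\begin{proof}
Let $(G,g)$ be the given approximation, and let $c_i=N^{-2}\lfloor N^2g(x_i)\rfloor$. Let $\omega$ consist of the noise on $[s_n,s_{n-1}]$ and the $\tilde B_k^\pm$. It is independent of $G$, $g$ and the $B_k^\pm$. In this proof $\Phi$, $\cl$ and $\pol$ refer to the time interval $[s_n,s_{n-1}]$.

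Call the index $i$ \emph{discarded} if $|x_i|>V_n-1$, or if there is $j$ with $0<x_j-x_i\le N^{-1/2}$ and
\begin{equation}\label{eq:disc}
c_j-c_i+\tilde B_k^-(x_j)-\tilde B_k^-(x_i)\ge2N^{-1/3},\qquad k=\lfloor x_i\rfloor.
\end{equation}
The set $S$ of remaining indices is a function of $(\bc,\omega)$. For fixed $\bc$, let $q_i(\bc)$ be the probability over $\omega$ that $i\in S$.

\emph{Step 1: each index is rarely kept.} Let $d_m=4^m\lceil N^{1/3}\rceil/N$ for $1\le m\le m_*$, where $m_*$ is the last index with $d_m\le N^{-1/2}$. Thus $m_*\ge c\log N$. Fix $i$ with $|x_i|\le V_n-1$, and put
\[Y_m=\big(B_k^-(x_i+d_m)-B_k^-(x_i)\big)/\sqrt{d_m}.\]
Define $\tilde Y_m$ in the same way from $\tilde B_k^-$. If $G$ and (R2) hold and $x_j=x_i+d_m$, then $c_j-c_i\ge\sqrt{d_m}\,Y_m-N^{-1/3}$. Since $\sqrt{d_m}\ge2N^{-1/3}$, in that case
\begin{equation}\label{eq:kept}
i\in S\quad\Longrightarrow\quad Y_m+\tilde Y_m\le2\ \text{ for all }m.
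\end{equation}

Both sequences are Gaussian Markov chains with covariance matrix $(2^{-|m-m'|})$, which has norm at most $3$. Hence $\ee\exp(\frac1{12}\sum Y_m^2)\le2^{m_*/2}$. Call a sequence \emph{exceptional} if at least $m_*/4$ of its terms exceed $z$ in absolute value. This has probability at most $2^{m_*/2}e^{-z^2m_*/48}$, which is at most $(NV_n)^{-2}$ for a suitable $z=z(\alpha)$. So, outside an event of probability $C/V_n$, the sequence $Y$ is exceptional for no $i$.

Fix such a realization. If $\tilde Y$ is not exceptional either, there are at least $m_*/2-1$ indices $m\ge2$ with $|Y_m|\le z$ and $|\tilde Y_{m-1}|\le z$. At each of them, given $\tilde Y_1,\dots,\tilde Y_{m-1}$, the probability that $\tilde Y_m>z+2$ is at least some $p(z)>0$. By \eqref{eq:kept},
\[q_i(\bc)\le N^{-2}+(1-p(z))^{m_*/2-1}\le N^{-3\kappa}\]
for some $\kappa=\kappa(\alpha)\in(0,\frac14]$.

Let $\Gamma$ be the set of $\bc$ with entries in $N^{-2}\mathbb Z$ such that $|c_0|\le V_n$ and, for all $i$, $|c_{i+1}-c_i|\le1$ and $q_i(\bc)\le N^{-3\kappa}$. Together with Lemma \ref{lem:R}, we have shown that $G_1=G\cap\{\bc\in\Gamma\}$ has probability at least $1-\ep-C/V_n\ge\frac12$.

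\emph{Step 2: resampling.} Describe a function by the following coordinates: for each $i$, its value at $x_i$ together with its bridge on the cell $[x_i,x_{i+1}]$ (when there is such a cell); and, as a last coordinate, its increments outside $[-V_n,V_n]$. In these coordinates $\pi_\bc$ is a product measure. On $G_1$, obtain $\hat g$ from $g$ by keeping the coordinates in $S$ and resampling all the others from $\pi_\bc$. Off $G_1$ put $\hat g=0$. Set $g'=\Phi\hat g$.

Condition on $G_1$. Let $\nu(\bc)$ be the law of $\bc$, and $\nu_\bc$ the law of $g$ given $\bc$. By Lemma \ref{lem:ref}(a), $\nu(\bc)\nu_\bc\le2e^{K+CV_n}\fm(\Omega_\bc)\pi_\bc$. Since $\sum_{\bc\in\Gamma}\fm(\Omega_\bc)\le2V_n+1$, Jensen's inequality bounds the mean relative entropy:
\begin{equation}\label{eq:ent}
\sum_\bc\nu(\bc)H(\nu_\bc\,|\,\pi_\bc)\le K+CV_n+\log(4V_n+2)\le CK.
\end{equation}
By the chain rule, $H(\nu_\bc|\pi_\bc)=\sum_iH_i$, where $H_i\geq0$ is the mean relative entropy of coordinate $i$ given all earlier ones. By convexity, the marginal on a fixed set $S$ has relative entropy at most $\sum_{i\in S}H_i$. Given $\bc$, our set $S$ is independent of $g$ and contains each coordinate with probability at most $N^{-3\kappa}$.

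It follows from \eqref{eq:ent} that the law of $(\bc,\omega,\hat g)$ has relative entropy at most $CN^{-3\kappa}K$ with respect to $\nu(\bc)\pp(d\omega)\pi_\bc(d\hat g)$. If $D$ is its density, then $\ee[(\log D)^+\,|\,G_1]\le CN^{-3\kappa}K+1$. By Markov's inequality and $K\ge N$, the event $G_2=G_1\cap\{\log D\le N^{-\kappa}K\}$ satisfies $\pp(G_1\setminus G_2)\le N^{-\kappa}$.

Any $G'\subseteq G_2$ satisfies \eqref{eq:mix}. Lemma \ref{lem:ref}(a) and $\fm\Phi=\fm$ then give the required domination by $\fm$.

\emph{Step 3: resampling barely changes the solution.} Let $G'$ be the part of $G_2$ on which (R1)--(R3) hold, the new bridges are bounded by $N^{-2/5}$, and the two new outer Brownian motions are bounded by $u+\log V_n$ at each distance $u$ from their starting points. Then $\pp(G_2\setminus G')\le C/V_n$.

Work on $G'$. Let $|y|\le V_{n-1}$, and let $\phi$ be either $f_n$ or $\hat g$. By (R1) and \eqref{eq:reg}, $|\phi(x)-f(y)|\le C\log^8V_n+(x-y)^2/8$ for all $x$. So Lemma \ref{lem:loc} gives $\pol_y^\phi(|x-y|>X_n/4)\le e^{-\gamma}$.

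Consider a discarded $i$ with $|x_i-y|\le X_n/2$. Then $|x_i|\le V_n-1$, so there is a $j$ as in \eqref{eq:disc}. The function $\phi$ is within $CN^{-2/5}$ of $c_i$ on $[x_{i-1},x_{i+1}]$, and of $c_j$ on $[x_{j-1},x_{j+1}]$. By (R3) and \eqref{eq:disc}, the values of $\phi+\cl(\cdot,y)$ on the second interval exceed those on the first by at least $N^{-1/3}$. Therefore
\[\pol_y^\phi([x_{i-1},x_{i+1}])\le e^{-\gamma N^{-1/3}}\le e^{-\gamma^{2/3}}.\]
There are at most $\gamma^2$ such indices. On what remains of $\{|x-y|\le X_n/4\}$ after removing their intervals, we have $\hat g=g$, and so $|\hat g-f_n|\le\delta$. This set has mass at least $1-2\gamma^2e^{-\gamma^{2/3}}$ under both measures $\pol_y^\phi$. Hence $|g'(y)-f_{n-1}(y)|\le\delta+e^{-\sqrt\gamma}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:step}]
On $\ce_\Lambda(0,1)$, Lemma \ref{lem:loc} gives
\begin{equation}\label{eq:move}
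|\Phi_{0,1}f-f|\le C\Lambda^8(1+\gamma^{-1})\quad\text{on }[-V,V].
\end{equation}
It suffices to obtain (iii) and the first half of (ii) with $\pp(G)\to1$ as $L\to\infty$, uniformly in $\gamma$ and $f$. Indeed, we can then replace the increments of $g$ outside $[-V,V]$ by independent Brownian ones, which preserves (iii). By \eqref{eq:move}, the second half of (ii) then holds with probability tending to $1$, and we include it in $G$.

Put $N_0=\lceil L^{1/60}\rceil$, so that $2N_0^6\le L^{1/8}$. Put also $\kappa_0=\kappa(1/60)$ and $\theta_1=1-\kappa_0/200$.

Suppose first that $\gamma<L^{1/15}$. The function $\varphi(x)=\inf_y\{f(y)+\Lambda^4|x-y|\}$ is $\Lambda^4$-Lipschitz and within $\Lambda^4(1+\gamma^{-1})$ of $f$. Use the mesh $1/N_0$ on $[-V,V]$, and sample $g$ from $\pi_\bc$ with $c_i=\varphi(x_i)$. With probability tending to $1$, $|g-\varphi|\le3$ on $[-V,V]$. Now \eqref{eq:move} gives the first half of (ii), and Lemma \ref{lem:ref}(b) gives (iii).

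Suppose now that $\gamma\ge L^{1/15}$. Let $\alpha=\kappa_0/24000$ and $\kappa=\kappa(\alpha)$, and define
\[M_1=L^{\kappa_0/120},\qquad M_{n+1}=M_n^{1+\kappa/200},\qquad N_n=\lceil M_n^{1/200}\rceil\qquad(n\ge1).\]
Let $n_*$ be the first $n$ with $M_n\ge\gamma^{61}$. For $1\le n\le n_*$ and large $L$ we have $L^\alpha\le N_n\le\gamma$ and $2^n\le N_n^{1/20}$.

We start at level $n_*$ with $N=\lfloor\gamma^{30}\rfloor$. On the event (R2), sample $g$ from $\pi_\bc$ with $c_i=f_{n_*}(x_i)$. Let $G$ be the event that (R2) holds and all the bridges are bounded by $N^{-2/5}$. By Lemmas \ref{lem:R} and \ref{lem:ref}(a), this is an $(n_*,V_{n_*}M_{n_*},C\gamma^{-12},C/V_{n_*})$-approximation.

Apply Lemma \ref{lem:contr} for $n=n_*,\dots,2$, with $N=N_n$ and $K=V_nM_n$. The induction closes because
\[N_n^{-\kappa}V_nM_n+CV_nN_n^2\le CV_{n-1}M_n^{1-\kappa/200}\le V_{n-1}M_{n-1}.\]
Then apply it once more with $n=1$, $N=N_0$ and $1/60$ in place of $\alpha$. The accumulated errors satisfy
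\[\delta\le C\gamma^{-12}+n_*e^{-\sqrt\gamma}\le\gamma^{-10},\qquad\ep\le N_0^{-\kappa_0}+\sum_{n\ge1}\big(N_n^{-\kappa}+C/V_n\big)\xrightarrow[L\to\infty]{}0,\]
so the hypotheses on $\delta$ and $\ep$ hold at every stage.

In the last application use \eqref{eq:mix}, followed by Lemmas \ref{lem:ref}(b) and \ref{lem:lip}. This gives domination by $e^{K'}\sigma$ with $\sigma\in\cc_{L^{1/8}}$ and
\[K'=N_0^{-\kappa_0}V_1M_1+C(1+V_1/N_0)\log N_0\le L^{\theta_1}.\qedhere\]
\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Constants may now depend on $a$, and we may assume that $L$ is large. Choose
\[\gamma=(t/L)^{1/3}\ge(aL)^{-1/3}.\]
Let $\mu_\gamma$ be the image of $\mu$ under $x\mapsto x/\gamma^2$, multiplied by a constant so that $[-aL^{2/3},aL^{2/3}]$ has mass $\sqrt{L/\gamma}$. Put
\[h_s(y)=\gamma^{-1}\log\int e^{\gamma\cl_{0,s}(x,y)}\mu_\gamma(dx).\]
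Then $\fh_t(x)=L^{-1/3}(h_L(L^{2/3}x)-h_L(0))$. Thus $\{\fh_t\in A\}=\{h_L\in A'\}$, where $A'$ depends on the increments in an interval of length $2aL^{2/3}$ and $\ww(A')\le e^{-L}$.

Let $s_*=L-\tau/\gamma^3$, where $\tau=\tau(a)\le1/(4a)$ will be chosen in Step 4. Then $s_*\ge3L/4$. The constants in Steps 1--3 do not depend on $\tau$.

\emph{Step 1: bounds at infinity.} Let $\mathcal G$ be the intersection of the events $\ce_{2L}(s,s')$ over $s<s'$ in $\{0,1,\dots,\lfloor L/2\rfloor+1\}\cup\{s_*\}$. Then $\pp(\mathcal G^c)\le e^{-L}$. In this step we work on $\mathcal G$ and use only these times, so that $|F_{s,s'}(x,y)|\le C(L+|x|+|y|)$.

Put $L'=(1+1/a)L$, and call $\phi$ \emph{tame at time $s$} if
\[-C_1(L+|y|+y^2/L)\le\phi(y)\le C_1(L+|y|)+\frac{y^2}{2(L'-s)}\quad\text{for all }y.\]
For a suitable $C_1$, each $h_s$ with $s\ge L/8$ is tame, even with $C_1-1$ in place of $C_1$. The lower bound comes from integrating over $|x|\le aL^{2/3}$. For the upper bound, \eqref{eq:adm} reads
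\[\int e^{-\gamma(1-1/a)x^2/2L}\mu_\gamma(dx)\le e^{a\gamma L^{1/3}}\sqrt{L/\gamma},\]
and we use
\[C|x|+\Big(1-\frac1a\Big)\frac{x^2}{2L}\le C'L+\frac{x^2}{2L'},\qquad\sup_x\Big\{\frac{x^2}{2L'}-\frac{(x-y)^2}{2s}\Big\}=\frac{y^2}{2(L'-s)}.\]

Let $\phi$ be tame at time $s$. Since $L'-s\ge(1+1/a)r$, Lemma \ref{lem:loc} applies with $z=0$, $E=C(L+y^2/r)$ and $\kappa$ depending only on $a$. It gives
\begin{equation}\label{eq:tame}
|\Phi_{s,s'}\phi(y)|\le C(L+y^2/r),\qquad\pol_y^\phi\big(|x|>C_2(L+|y|)\big)\le e^{-\gamma L}.
\end{equation}
Note that $\gamma L\ge cL^{2/3}$ and $2\gamma^{-1}e^{-\gamma L}\le\delta_*$. So for two tame functions,
\begin{equation}\label{eq:cone}
|\Phi_{s,s'}\phi(y)-\Phi_{s,s'}\phi'(y)|\le\delta_*+\sup_{|x|\le C_2(L+|y|)}|\phi(x)-\phi'(x)|.
\end{equation}

\emph{Step 2: most times are regular.} For integers $j\in[L/4,L/2]$, let $f^j$ be the continuous function which equals $h_j$ on $[-V,V]$ and is constant on either side. Call $j$ \emph{good} if $\ce_{r\Lambda^3}(j-r,j)$ holds for all $r\in\{1,2,4,\dots\}$ with $r\le L/8$.

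For fixed $r$, and $j$ in a fixed residue class modulo $r$, these events are independent. More than $L/(r\Lambda^2)$ of them fail with probability at most $2^Le^{-L\Lambda}$. Hence, outside an event of probability $e^{-L}$, all but $CL/\Lambda$ of the times $j$ are good.

We claim that, on $\mathcal G$, $f^j$ is regular whenever $j$ is good. By \eqref{eq:tame}, for each such $r$ and for $|y|\le3V$, the value $h_j(y)$ is within $C(\gamma^{-1}+r\Lambda^2)$ of
\[\gamma^{-1}\log\int_{|x|\le4C_2V}p_{r/\gamma}(x-y)e^{\gamma h_{j-r}(x)}dx.\]
This function of $y$ becomes convex after adding $y^2/2r$. Fix $|y|\le2V$ and let $D(d)=(h_j(y+d)-h_j(y))/|d|$. For $1\le|d|\le L/16$, choose $r\in[|d|,2|d|)$ and apply convexity at $y,y+d,y+2d$ to get
\[D(d)\le D(2d)+C\big(\Lambda^2+\gamma^{-1}/|d|\big).\]
For $L/16\le|d|\le4V$, tameness gives $D(d)\le C\Lambda^2$. Iterating at most $C\Lambda$ times,
\[h_j(y+d)-h_j(y)\le C(\Lambda^3|d|+\gamma^{-1}),\qquad1\le|d|\le4V.\]
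Both signs of $d$ are allowed, and two points at distance less than $1$ can be compared through a third. This proves \eqref{eq:reg}.

\emph{Step 3: some attempt succeeds.} For each $j$ such that $f^j$ is regular, apply Proposition \ref{prop:step} to $f^j$ on the time interval $[j,j+1]$, with fresh auxiliary variables. Call the result $(G_j,g^j)$, and put $G_j=\emptyset$ when $f^j$ is not regular. The construction is measurable in $f^j$, since the densities in Lemma \ref{lem:contr} can be chosen jointly measurable.

Regularity of $f^j$ is decided at time $j$, and given the past each attempt fails with probability at most $e^{-10}$. So the probability that at least $L/10$ attempts are made and all of them fail is at most $e^{-L}$. With Steps 1 and 2,
\begin{equation}\label{eq:succ}
\pp\Big(\mathcal G\cap\bigcup_jG_j\Big)\ge1-3e^{-L}.
\end{equation}
The pair $(G_j,g^j)$ is independent of the noise after time $j+1$. By Proposition \ref{prop:step}(iii) and Lemma \ref{lem:lip}, with $b=L^{1/8}$ and $|I|=2aL^{2/3}$,
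\begin{equation}\label{eq:refbound}
\pp\big(G_j,\ \Phi_{j+1,L}g^j\in A'\big)\le\exp\big(-L+L^{\theta_1}+CL^{23/24}\big).
\end{equation}

On $\mathcal G\cap G_j$, the function $f^j$ is tame at time $j$, and $g^j$ is tame at time $j+1$. By \eqref{eq:cone} and Proposition \ref{prop:step}(ii), $|h_{j+1}(y)-g^j(y)|\le2\delta_*$ for $|y|\le L\Lambda^{1/2}$. A second use of \eqref{eq:cone} gives
\begin{equation}\label{eq:close}
|h_{s_*}(y)-\Phi_{j+1,s_*}g^j(y)|\le3\delta_*\qquad\text{for }|y|\le L\Lambda^{1/4}.
\end{equation}

\emph{Step 4: the last interval of time.} Return to unscaled variables by setting $\phi(x)=\gamma h_{s_*}(x/\gamma^2)$ and $\phi'(x)=\gamma\Phi_{j+1,s_*}g^j(x/\gamma^2)$. The remaining unscaled time is $\tau$. On $\mathcal G\cap G_j$, by \eqref{eq:tame}, both functions are bounded in absolute value by $\beta(\gamma L+x^2)$, for some $\beta=\beta(a)\ge1$. Choose $\tau\le1/(4a)$ as required by Lemma \ref{lem:gir} for this $\beta$. In that lemma take
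\[\ell=L,\qquad\Delta=3\gamma\delta_*,\qquad R=C_3\big(t^{2/3}+\sqrt{\gamma L}\big).\]
For $C_3$ large, $R$ exceeds the required multiple of $L^{1/3}$, and $R/4\ge at^{2/3}$. Also $R/\gamma^2\le CL$, so \eqref{eq:close} gives $|\phi-\phi'|\le\Delta$ on $[-R,R]$.

If $\gamma<L^{1/15}$, then $R\le CL^{4/5}$ and $\Delta^2R\le C\Lambda^{18}L^{14/15}$. Otherwise $\Delta^2R\le C\gamma^{-16}L\le C$. Apply Lemma \ref{lem:gir} conditionally on the noise up to time $s_*$ and on the auxiliary variables. With \eqref{eq:succ}, it gives
\[\pp(h_L\in A')\le CLe^{-L}+\exp\big(C\Lambda^9L^{29/30}\big)\sum_j\pp\big(G_j,\ \Phi_{j+1,L}g^j\in A'\big).\]
By \eqref{eq:refbound}, this proves \eqref{eq:main} for any $\theta\in(\max\{\theta_1,29/30\},1)$.

Letting $L\to\infty$ in \eqref{eq:main} shows that $\fh_t$ has a density $\rho$. Applying \eqref{eq:main} to $A=\{\rho>\lambda\}$ gives
\[\ww(\rho>\lambda)\le\exp\big(-(\log(\lambda/C_a))^{1/\theta}\big),\qquad\lambda>C_a.\]
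Since $\theta<1$, this bounds all the moments of $\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:drift}]
A law with finite entropy relative to Wiener measure has a decomposition of the stated form, and under that law its density is $\rho=e^{M+Q/2}$, where $M=\int v\,d\mathcal B$ and $Q=\int v^2$; see \cite{Fol}. We have $e^{Q/12}=\rho^{1/3}(e^{-M/2-Q/8})^{2/3}$ and $\ee e^{-M/2-Q/8}\le1$. H\"older's inequality gives $\ee e^{Q/12}\le(\int\rho^2d\ww)^{1/3}$, which is bounded by Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fp}]
The bound \eqref{eq:main} passes to weak limits: for open sets by the portmanteau theorem, and then for Borel sets by outer regularity of $\ww$. Wu \cite{Wu2} proved that, as $t\to\infty$,
\[2^{1/3}t^{-1/3}\Big(\log\cz\big(0,2^{1/3}t^{2/3}x;\,t,2^{1/3}t^{2/3}y\big)+\frac t{24}\Big)\longrightarrow\mathcal S(x,y)\]
in law, uniformly on compact sets.

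Let $D$ be a finite set containing $x_0$. The measure
\[\sum_{x\in D}\exp\big(2^{-1/3}t^{1/3}h_0(x)\big)\,\delta_{2^{1/3}t^{2/3}x}\]
is $(3a,t)$-admissible for all large $t$. By Theorem \ref{thm:main} and Brownian scaling, \eqref{eq:main} holds with constant $C_{3a}$ for the increments of $2^{-1/2}\max_{x\in D}\{h_0(x)+\mathcal S(x,\cdot)\}$ on $[-a,a]$.

Now let $D$ increase to a countable set for which the points $(x,h_0(x))$ are dense in the finite part of the graph of $h_0$. The maxima increase to $\fh$. This function is continuous, since $\mathcal S(x,y)+(x-y)^2$ is continuous and grows at most polylogarithmically \cite{DOV}. By Dini's theorem the convergence is uniform on $[-a,a]$, so \eqref{eq:main} holds in the limit. The other conclusions were deduced from \eqref{eq:main} alone.
\end{proof}

\end{document}
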